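# Surgery in codimension at least three does not preserve positive Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract:** *We show that in every dimension $n\ge 13$ there is a closed Ricci positive manifold on which a single surgery, of dimension at least two and codimension greater than $n/2$, produces a manifold with no metric of positive Ricci curvature. We also show that for $n\ge 9$ there are two closed $n$-manifolds of positive scalar curvature with the same finite fundamental group, of which one is Ricci positive and the other has no metric of non-negative Ricci curvature.*

*Mathematics Subject Classification:* 53C20, 53C21, 53C23, 57R65.

*Keywords:* positive Ricci curvature, surgery, fundamental group, collapse.

## §1 Introduction

This paper concerns closed connected manifolds with finite fundamental group, and the effect of surgery on their curvature. A surgery of dimension $q$ on an $n$-manifold replaces an embedded $S^q\times D^{n-q}$ by $D^{q+1}\times S^{n-q-1}$. Its codimension is $n-q$. The existence theory for positive scalar curvature rests on the following result.

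**Theorem 1.1.** ([GL], [ScY]). *The class of closed manifolds admitting positive scalar curvature is closed under surgeries of codimension at least three.*

For positive Ricci curvature the corresponding statement is false when $q=0$, since such a surgery can make the fundamental group infinite, contrary to Myers' theorem. If $2\le q\le n-3$, however, the fundamental group does not change. Ricci positive surgery theorems have been proved by Sha and Yang [ShY], Wraith [Wr] and Reiser [R], all under strong assumptions on the metric near the surgery sphere. It has remained open whether such assumptions can be dispensed with, as they can in Theorem 1.1 (see [R], §1).

A counterexample requires a new obstruction. To the best of our knowledge, every known obstruction to positive Ricci curvature on a closed manifold with finite fundamental group is either an obstruction to positive scalar curvature or a restriction on the group itself. The main result of the second kind is:

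**Theorem 1.2.** ([KW], Corollary 2). *The fundamental group of a closed $n$-manifold of non-negative Ricci curvature has a nilpotent subgroup of index at most $C(n)$ which is generated by at most $n$ elements.*

For infinite fundamental groups there are rigidity theorems which see more of the topology ([CG], [C], [KW]). Our aim is to find an obstruction of this type for certain finite groups, and so to answer the surgery question in the negative.

**Theorem 1.3.** *For every $n\ge 13$ there is a closed $n$-manifold of positive Ricci curvature, and a surgery on it of dimension $q$ with $2\le q<n/2$, whose result admits no metric of positive Ricci curvature. If $n-2$ is prime we can take $q\le 4$.*

**Theorem 1.4.** *For every $n\ge 9$ there are closed $n$-manifolds $M$ and $M'$ with the same finite fundamental group, such that*

1. *$M$ admits positive Ricci curvature;*
2. *$M'$ admits positive scalar curvature, and its universal cover admits positive Ricci curvature;*
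3. *$M'$ admits no metric of non-negative Ricci curvature.*

The groups and the obstruction are as follows.

**Definition 1.5.** Let $\ell$ and $p$ be primes with $7\le \ell\le n-2$ and $p\equiv 1 \bmod \ell$, and put $m=\ell-2$. Let $t$ generate a group of order $\ell$. Let $t$ act diagonally on $A=\mathbb F_p^m$, its eigenvalues being all but one of the primitive $\ell$-th roots of unity, and trivially on $A_0=\mathbb F_p^{\,n-\ell-1}$. With $I$ the binary icosahedral group, set
$$B=A\oplus A_0,\qquad G=G(n,\ell,p)=(B\rtimes\langle t\rangle)\times I .$$
Let $\theta_1,\dots,\theta_m:B\to\mathbb F_p$ be the coordinates of $A$, extended by zero on $A_0$. If $\pi_1(M)=G$, let $M_B$ be the covering space with fundamental group $B$, and define
$$\Theta(M)=\theta_1\cup\dots\cup\theta_m\in H^m(M_B;\mathbb F_p).$$

Both theorems follow from the next two propositions, which are proved in §2 and §3 respectively.

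**Proposition 1.6.** *For each $G=G(n,\ell,p)$ there is a closed oriented Ricci positive $n$-manifold $M$ with $\pi_1(M)=G$. Moreover its universal cover is not spin, and the classifying map $M_B\to K(B,1)$ is zero in oriented bordism.*

**Proposition 1.7.** *There is a number $p_0=p_0(n)$ with the following property. If $M$ is a closed $n$-manifold of non-negative Ricci curvature and $\pi_1(M)=G(n,\ell,p)$ with $p\ge p_0$, then $\Theta(M)\ne0$.*

The idea behind Proposition 1.7 is that $G$ only just fits into dimension $n$. When $p$ is large the manifold collapses, possibly on several scales. The group $A_0$ accounts for $n-\ell-1$ dimensions, the action of $t$ on $A$ for $\ell-1$, and the perfect group $I$ for two. This leaves no freedom in the collapsed directions, and they behave cohomologically like tori.

**Proof of Theorem 1.4.** Take $\ell=7$ and a prime $p\ge p_0$ with $p\equiv1 \bmod 7$, and let $M$ be given by Proposition 1.6. Let $V$ be a compact parallelizable $(n+1)$-manifold with fundamental group $G$, built from handles of index at most two, and put $M'=\partial V$. Then $\pi_1(M')=G$. As $M'$ arises from $S^n$ by surgeries of dimensions zero and one, it admits positive scalar curvature.

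The universal cover of $V$ is parallelizable, has simply-connected boundary, and has the homology of a wedge of 2-spheres. By [Sm] it is a boundary connected sum of copies of $S^2\times D^{n-1}$. So the universal cover of $M'$ is a connected sum of copies of $S^2\times S^{n-2}$, which is Ricci positive by [ShY].

Finally, $\Theta(M')$ has degree five and extends over a covering space of $V$, which has the homotopy type of a 2-complex. Hence $\Theta(M')=0$, and Proposition 1.7 gives (3). $\square$

**Proof of Theorem 1.3.** Choose a prime $\ell$ with $n/2+3\le\ell\le n-2$, taking $\ell=n-2$ if this is prime. For $13\le n\le52$ one of $11,13,17,23,29$ will do. For larger $n$ we use the fact that there is a prime between $x$ and $6x/5$ when $x\ge25$ ([N]). Put $d=n-m$, so that $2(d+1)\le n$, and $d=4$ if $\ell=n-2$. Take $p\ge p_0$ as in Definition 1.5, and $M$ as in Proposition 1.6.

Consider the map $M\to K(G,1)\times BSO$ classifying the universal cover and the stable normal bundle. It is 2-connected, because the universal cover is not spin. By surgery below the middle dimension ([Wa], Theorem 1.2), finitely many surgeries of dimensions $2,\dots,d$ lead to a bordant map $M'\to K(G,1)\times BSO$ which is $(d+1)$-connected.

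Every $z\in H^d(M'_B;\mathbb F_p)$ is then pulled back from $K(B,1)\times BSO$. Therefore $\langle\Theta(M')\cup z,[M'_B]\rangle$ is a characteristic number of the oriented bordism class of $M'_B\to K(B,1)$. This class equals that of $M_B$, which is zero. By Poincaré duality $\Theta(M')=0$, so $M'$ admits no Ricci positive metric. The first surgery in the sequence after which no Ricci positive metric exists is the one we want. $\square$

The proof does not identify this surgery. Nor does it give a value for $p_0$, which comes from a compactness argument. Large fundamental groups are essential to the method, and so the following remains.

**Open question.** *Do surgeries of dimension at least two and codimension at least three preserve the existence of Ricci positive metrics on simply-connected manifolds?*

## §2 Torus bundles over punctured space forms

In this section we prove Proposition 1.6. We start from a flat torus bundle over a three-dimensional spherical space form, remove some balls from the base, and collapse a circle in the fibre over each new boundary component. The local model is a version of the Sha–Yang surgery [ShY]. As in Anderson's work [A], it is based on the Riemannian Schwarzschild metric.

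Near a point, write the unit round metric on $S^3$ as $dr^2/(1-r^2)+r^2ds_2^2$. Let $S^1_\lambda$ be a circle of length $\lambda$.

**Lemma 2.1.** *Fix $\rho\in(0,1)$. For all sufficiently small $\lambda$, the subset $\{r\le\rho\}\times S^1_\lambda$ of $S^3\times S^1_\lambda$ can be replaced by $S^2\times D^2$ so that the resulting metric is smooth, is invariant under the circle action, and has positive Ricci curvature in the interior of $S^2\times D^2$.*

**Proof.** Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $[0,\rho/2]$, $\chi>0$ on $[0,\rho)$ and $\chi=0$ on $[\rho,1)$. For small $\mu>0$ put
$$U(r)=1-2\mu\int_r^\rho\frac{\chi(s)}{s^2}\,ds,\qquad W(r)=1-r^2-\frac{4\mu}{\rho}\chi(r).$$
The function $U$ has a unique zero $r_0$. This zero is simple, and $r_0/\mu\to2$ as $\mu\to0$. For $r\ge r_0$ consider
$$\frac{dr^2}{UW}+r^2ds_2^2+U\,d\psi^2 .$$
This is the product metric for $r\ge\rho$. Using $\sqrt U$ as a radial coordinate, we see that it closes up smoothly at $r_0$ if $\psi$ has period $\lambda=2\pi r_0^2/(\mu\sqrt{W(r_0)})$. The period is continuous in $\mu$ and tends to zero with $\mu$, so every small $\lambda$ occurs.

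The doubly warped product formulas give the eigenvalues of the Ricci tensor in the circle, radial and sphere directions:
$$\mathrm{Ric}_\psi=-\frac{\mu\sqrt W}{r^2}\big(\chi\sqrt W\big)',\qquad \mathrm{Ric}_r=\mathrm{Ric}_\psi-\frac{UW'}{r},\qquad \mathrm{Ric}_S=\frac{1-W\,(rU)'}{r^2}-\frac{UW'}{2r}.$$
For small $\mu$ we have $W>0$ and $W'<0$ on $[r_0,\rho]$, so the first two are positive on $[r_0,\rho)$. On $[r_0,\rho/2]$ we have $0<(rU)'\le1+4\mu/\rho$ and $W<1-4\mu/\rho$, so $\mathrm{Ric}_S>0$ there. On $[\rho/2,\rho]$ we have $\mathrm{Ric}_S=2+O(\mu)$. $\square$

Let $\zeta=e^{2\pi i/\ell}$, and set
$$\Lambda=\mathbb Z[\zeta]\oplus\mathbb Z^{n-\ell-2},\qquad \Gamma=I\times\mathbb Z/p\times\langle t\rangle .$$
The lattice $\Lambda$ has rank $n-3$. Let $\Gamma$ act on it through $\langle t\rangle$, with $t$ multiplying the first summand by $\zeta$ and fixing the second. Since $\ell p$ is coprime to $120$, the group $\Gamma$ also acts freely on $S^3$, with $I$ acting by left multiplication and the cyclic factors by right multiplication. Give the torus $T=(\Lambda\otimes\mathbb R)/\Lambda$ a $\Gamma$-invariant flat metric. Then $(S^3\times T)/\Gamma$ is an oriented flat bundle over $S^3/\Gamma$, with fundamental group $\Lambda\rtimes\Gamma$.

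Each primitive $\ell$-th root of unity in $\mathbb F_p$ is a simple eigenvalue of $t$ on $\Lambda/p\Lambda$. Let $\Lambda_0\subset\Lambda$ be the preimage of the eigenline whose eigenvalue does not occur in $A$. Then
$$(\Lambda/\Lambda_0)\rtimes\Gamma=G,\qquad(\Lambda/\Lambda_0)\times\mathbb Z/p=B .$$
Choose a primitive vector $v_1\in\mathbb Z[\zeta]$ spanning this eigenline modulo $p$. Extend it to a basis $v_1,w_2,\dots,w_{n-3}$ of $\Lambda$, and put $v_i=v_1+pw_i$ for $i\ge2$. The vectors $v_i$ are primitive in $\Lambda$, and they generate $\Lambda_0$.

For a primitive $v\in\Lambda$ we can write $T=(S^1_{|v|}\times v^\perp)/(\Lambda/\mathbb Zv)$. Here the group acts by rotations on the circle, and freely by translations on $v^\perp$. We can therefore form the smooth compact manifold
$$P(v)=(S^2\times D^2\times v^\perp)/(\Lambda/\mathbb Zv),$$
whose boundary is $S^2\times T$.

**Definition 2.2.** Choose $n-3$ small disjoint balls in $S^3/\Gamma$. Let $M$ be obtained from $(S^3\times T)/\Gamma$ by replacing the part over the $i$-th ball with $P(v_i)$, for each $i$.

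**Lemma 2.3.** *The manifold $M$ admits a metric of positive Ricci curvature.*

**Proof.** Shrink the metric on $T$ until Lemma 2.1 applies with each $\lambda=|v_i|$. Taking local products with $v_i^\perp$ gives a metric $g$ on $M$ with $\mathrm{Ric}\ge0$.

We work on the $\Gamma$-cover of $M$, on which $T$ acts isometrically. Let $X_w$ be the Killing field generated by $w\in\Lambda\otimes\mathbb R$. Denote the interiors of the inserted pieces in this cover by $P_\alpha$, and their vectors by $v_\alpha$. The $v_\alpha$ span $\Lambda\otimes\mathbb R$.

Outside the pieces, the null vectors of $\mathrm{Ric}$ are the values of the fields $X_w$. In $P_\alpha$ they are the values of the $X_w$ with $w\perp v_\alpha$. In both cases $X_w$ is parallel on the region concerned, and $g(X_w,X_{w'})=\langle w,w'\rangle$ there for all $w'$.

For each $\alpha$, choose a smooth $T$-invariant function $f_\alpha$ with $\Delta f_\alpha=-1$ outside $P_\alpha$, where $\Delta=\mathrm{tr\,Hess}$. This is possible since the Laplacian can be prescribed inside $P_\alpha$ so as to have total integral zero. We make these choices $\Gamma$-equivariantly. Then the tensor
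$$\kappa=\sum_\alpha f_\alpha\,X_{v_\alpha}^\flat\otimes X_{v_\alpha}^\flat$$
is invariant under $T$ and $\Gamma$. The derivative of the Ricci tensor of $g+\epsilon\kappa$ at $\epsilon=0$ is ([B], 1.174)
$$\mathrm{Ric}'_{ij}=\tfrac12\big(\nabla^k\nabla_i\kappa_{jk}+\nabla^k\nabla_j\kappa_{ik}-\Delta\kappa_{ij}-\nabla_i\nabla_j\mathrm{tr}\,\kappa\big).$$
Where $X_w$ is parallel we have $\nabla_{X_w}\kappa=\mathcal L_{X_w}\kappa=0$. So for a non-zero null vector $X_w$,
$$\mathrm{Ric}'(X_w,X_w)=-\tfrac12\Delta\big(\kappa(X_w,X_w)\big)=-\tfrac12\sum_\alpha\langle w,v_\alpha\rangle^2\Delta f_\alpha=\tfrac12\sum_\alpha\langle w,v_\alpha\rangle^2>0 .$$
The last equality also holds in $P_\alpha$, since $\langle w,v_\alpha\rangle=0$ there.

Thus $\mathrm{Ric}'$ has a positive lower bound on a neighbourhood of the null set in the unit tangent bundle. Off this neighbourhood, $\mathrm{Ric}$ has a positive lower bound by compactness. Hence $g+\epsilon\kappa$ is Ricci positive for small $\epsilon>0$, and it descends to $M$. $\square$

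**Proof of Proposition 1.6.** Removing the balls does not change the fundamental group, and attaching $P(v_i)$ kills $v_i$. So $\pi_1(M)=G$. The metric is given by Lemma 2.3.

The universal cover contains the product of a punctured $S^3$ with the torus $(\Lambda\otimes\mathbb R)/\Lambda_0$. Suppose the universal cover had a spin structure. On this product, its difference from the translation-invariant spin structure would be a homomorphism $\Lambda_0\to\mathbb Z/2$. The circle in the direction $\zeta^jv_1$ bounds a disc in one of the inserted pieces, and the rotation-invariant framing does not extend over that disc. So the homomorphism would be non-zero on each of $v_1,\zeta v_1,\dots,\zeta^{\ell-1}v_1$. This is impossible, as these vectors sum to zero and $\ell$ is odd.

Finally, $M_B$ is obtained from $(S^3/(\mathbb Z/p))\times T$ by inserting pieces $P(v)$ with $v\in\Lambda_0$. An oriented bordism between the two is given by attaching copies of $(D^3\times D^2\times v^\perp)/(\Lambda/\mathbb Zv)$ to a cylinder. The homomorphism to $B$ extends over this bordism, because each $v$ maps to zero. The torus $T$ has a circle factor in the direction $v_1$, which also maps to zero in $B$. Filling this circle with a disc gives a null-bordism over $K(B,1)$. $\square$

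## §3 Short loops and cup products

It remains to prove Proposition 1.7. Our scheme of repeatedly rescaling at regular points and passing to covers follows Fukaya and Yamaguchi [FY] and Kapovitch and Wilking [KW]. In particular, Proposition 3.3 and Lemma 3.4 are adaptations of the product and gap arguments in [KW]. We must also compare short loops at distant points. This is done in [KW] by the Rescaling Theorem; we derive what we need from a theorem of Colding and Naber.

When dealing with sequences we omit the index and pass to subsequences freely. We write $a\ll b$ if $a/b\to0$, and $X/\rho$ for the space $X$ with distances divided by $\rho$. A *limit space* is a pointed Gromov–Hausdorff limit of complete $n$-manifolds with $\mathrm{Ric}\ge0$. We use the following facts about such manifolds and their limits.

**(A)** ([CC1], [CC2]). A line in a limit space splits off isometrically. The renormalized volumes subconverge to a doubling measure. For this measure almost every point is *regular*, meaning that all its tangent cones equal $\mathbb R^d$ for one $d\le n$.

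**(B)** ([FY]). Actions of closed groups of isometries subconverge equivariantly, and the quotients converge to the quotient of the limit.

**(C)** ([CC1], [CC3]; in this form, [KW], §1 and Lemma 2.1). For a harmonic map $u=(u^1,\dots,u^d)$ put
$$\Psi(u)=\sum_{a,b}|\langle\nabla u^a,\nabla u^b\rangle-\delta_{ab}|+\sum_a|\mathrm{Hess}\,u^a|^2 .$$
If $(X,y)\to\mathbb R^d$, then on the balls about $y$ of any fixed radius there are uniformly Lipschitz harmonic maps $u$ which converge to the identity, and for which the mean of $\Psi(u)$ tends to zero. Conversely, suppose that uniformly Lipschitz harmonic maps $u$ with $u(y)=0$ are given on balls about $y$ with radii tending to infinity. If the mean of $\Psi(u)$ on $B(y,\rho)$ tends to zero for each $\rho$, then any limit of $(X,y)$ is a product $\mathbb R^d\times Z$, and $u$ converges to the projection.

**(D)** ([CN], Theorem 1.1). Let $\gamma:[0,1]\to X$ be a unit speed minimizing geodesic, let $\tau,\tau'\in(\delta,1-\delta)$, and let $r<r_0(n)\delta$. Then the Gromov–Hausdorff distance between $B(\gamma(\tau),r)$ and $B(\gamma(\tau'),r)$ is at most $C(n)\delta^{-1}r|\tau-\tau'|^{\alpha(n)}$, where $\alpha(n)>0$.

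**(E)** ([Gi], [KL]). If $\mathbb R^d\times Z$ is a limit space, with $Z$ compact and not a point, then $Z$ is an $\mathrm{RCD}(0,n)$ space. If all tangent cones at some point of $Z$ equal $\mathbb R$, then $Z$ is an interval or a circle.

We add three standard observations.

First, suppose that in (B) the limit quotient is $\mathbb R^d\times K$. The coordinate lines lift to lines, so by (A) the limit upstairs splits as $\mathbb R^d\times Z$. The group acts only on $Z$, with quotient $K$.

Second, a Gromov–Hausdorff approximation to a fixed flat manifold can be made continuous, using a partition of unity and the centre of mass. This multiplies its error by a bounded factor. The same applies to an approximation followed by a Lipschitz map to a flat torus.

Third, a distance non-increasing surjection between isometric compact metric spaces is an isometry ([BBI], Theorem 1.6.15).

If $\pi_1(X)$ is abelian we write it additively. For $b\in\pi_1(X)$, let $|b|_x$ be the length of a shortest loop at $x$ in the class $b$. This is the distance by which $b$ moves any lift of $x$ to the universal cover $\tilde X$.

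**Lemma 3.1.** *For $0<\delta<1/2$ there is a constant $C=C(n,\delta)$ with the following property. Let $X$ be a closed $n$-manifold with $\mathrm{Ric}\ge0$ and abelian fundamental group, and let $\gamma:[0,1]\to X$ be a minimizing geodesic. Then $|b|_{\gamma(\tau')}\le C|b|_{\gamma(\tau)}$ for all $b\in\pi_1(X)$ and all $\tau,\tau'\in[\delta,1-\delta]$.*

**Proof.** Scale $\gamma$ to have length $1/\sqrt2$. By iteration, it suffices to prove the inequality when $|\tau-\tau'|$ is below some positive constant depending on $n$ and $\delta$. If this fails, there is a sequence with $|\tau-\tau'|\to0$ and $|b|_{\gamma(\tau)}\ll|b|_{\gamma(\tau')}$. These two lengths differ by at most $2|\tau-\tau'|$, so both tend to zero. Let $r$ be their geometric mean.

Let $N=\tilde X\times\tilde X\times\mathbb R\times S^1$, where the circle has length $r^2$. This manifold has $\mathrm{Ric}\ge0$, and it carries the free isometric involution
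$$\iota(x,y,s,z)=\big((-b)\cdot y,\ b\cdot x,\ -s,\ -z\big),$$
where $-z$ is the antipode of $z$. Given a lift $\tilde\gamma$ of $\gamma$, consider the unit speed geodesic $\bar\gamma=(\tilde\gamma,\tilde\gamma,0,z_0)$. Both $N$ and $N/\iota$ map to the symmetric square of $X$ without increasing distances, and the image of $\bar\gamma$ there is minimizing of length one. So $\bar\gamma$ is minimizing in both spaces, and (D) applies to both.

Divide distances by $r$. The closed unit balls in $N$ about $\bar\gamma(\tau)$ and $\bar\gamma(\tau')$ then have a common limit $D$. The two corresponding balls in $N/\iota$ also have a common limit.

As $\iota$ moves $\bar\gamma(\tau')$ by a distance $\gg r$, this second limit is $D$. As $\iota$ moves $\bar\gamma(\tau)$ by a distance $\ll r$, it is also $D/\iota_\infty$, for an isometric involution $\iota_\infty$ of $D$. This involution is non-trivial, since it reflects the factor $\mathbb R$. The quotient map $D\to D/\iota_\infty$ now contradicts our third observation. $\square$

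From now on $X=M_B$, where $M$ is a closed $n$-manifold with $\mathrm{Ric}\ge0$ and $\pi_1(M)=G(n,\ell,p)$. The group $\langle t\rangle\times I$ acts freely and isometrically on $X$, and $|tb|_{tx}=|b|_x$ for $b\in B$.

**Corollary 3.2.** *There is a constant $C=C(n)$ such that the set*
$$E=\{x\in X:\ |tb|_x\le C|b|_x\text{ for all }b\in B\}$$
*has at least half the volume of $X$.*

**Proof.** Let $\delta=1/(20n)$. Call $(x,z)$ *extendable* if a minimizing geodesic from $x$ to $z$ remains minimizing when lengthened beyond $z$ by the factor $1+\delta$. That geodesic is then unique. For fixed $x$, such points $z$ form the image of $X$ under radial contraction towards $x$. By Bishop's comparison they fill a proportion at least $(1+\delta)^{-n}\ge0.95$ of $X$.

Call $(x,z)$ *good* if both $(x,z)$ and $(z,x)$ are extendable. The proportion of good pairs is at least $0.9$. For a good pair, Lemma 3.1 compares both $|b|_x$ and $|b|_z$ with the length of $b$ at the midpoint. So $|b|_x$ and $|b|_z$ agree up to a factor depending only on $n$.

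For a proportion at least $0.8$ of the points $x$, there is a $z$ with both $(x,z)$ and $(tx,z)$ good. For these points, $|tb|_x\le C|tb|_{tx}=C|b|_x$. $\square$

Suppose now that Proposition 1.7 is false. Then for some fixed $n$ and $\ell$ we have a sequence of manifolds $X=M_B$ with $p\to\infty$ and $\Theta(M)=0$. All statements below refer to sufficiently late terms of a suitable subsequence.

**Proposition 3.3.** *There are integers $0=d_0<d_1<\dots<d_J=n$, points $x_0,\dots,x_J\in X$, scales*
$$\mathrm{diam}\,X=\sigma_0\gg r_1\gg\sigma_1\gg\dots\gg r_J>\sigma_J=0,$$
*and, for $j\ge1$, smooth maps $u_j:B(x_j,10r_j)\to\mathbb R^{d_j}$ with $u_j(x_j)=0$, such that the following hold.*

*(a) For $j<J$ we have $x_j\in E$ and $d(x_j,x_{j+1})\le6\sigma_j$. Moreover*
$$(X/\sigma_j,x_j)\to Y_j=\mathbb R^{d_j}\times K_j,\qquad 0<\mathrm{diam}\,K_j\le1,$$
*and for $j\ge1$ the maps $u_j/\sigma_j$ converge to the projection. Before rescaling, the error in this Gromov–Hausdorff convergence is $\ll r_{j+1}$ on balls of radius $O(\sigma_j)$.*

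*(b) If $j\ge1$ and $\sigma_j\ll\rho\ll\sigma_{j-1}$, then $(X/\rho,x_j)\to\mathbb R^{d_j}$. If also $\rho=O(r_j)$, then $u_j/\rho$ subconverges on its domain to an isometric map. This holds along every subsequence, and for $j=J$ the condition $\sigma_J\ll\rho$ just means $\rho>0$. The derivative of $u_J$ at $x_J$ is invertible.*

*(c) For some $j<J$, the action of $I$ converges to a non-trivial action on $Y_j$ which preserves the $\mathbb R^{d_j}$ coordinate.*

**Proof.** Start with any $x_0\in E$. We proceed by induction, maintaining the extra condition
$$\mathrm{vol}\big(E\cap B(x_j,5\sigma_j)\big)\ge c\,\mathrm{vol}\,B(x_j,5\sigma_j).\tag{$*$}$$
Here and below, $c$ denotes various positive constants independent of the term of the sequence. For $j=0$ this is Corollary 3.2.

Suppose $x_j$, $\sigma_j$ and $Y_j$ are given. By $(*)$, the renormalized volume on $E\cap B(x_j,5\sigma_j)$ subconverges to a non-zero measure, which is dominated by the limit measure of $Y_j$. By (A) and the Lebesgue differentiation theorem, it has positive density at some regular point $z$. The tangent cone at $z$ is $\mathbb R^d$, and $d>d_j$ because $K_j$ is not a point. Put $d_{j+1}=d$, and choose $y\in X$ converging to $z$.

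Let $r=r_{j+1}$ be such that $r/\sigma_j\to0$ sufficiently slowly. Then the error condition in (a) holds, and $(X/\rho,y)\to\mathbb R^d$ whenever $r\le\rho\ll\sigma_j$. Also $E$ fills a proportion at least $c$ of $B(y,r)$.

Apply (C) to $X/r$ to obtain a harmonic map $u$ on $B(y,100r)$. By the weak $(1,1)$ maximal inequality there is a set $\Omega\subset B(y,r)$, of relative volume tending to one, with the following property. The mean of $\Psi(u)$ over $B(x,\rho)$, computed at scale $r$, tends to zero uniformly for $x\in\Omega$ and $0<\rho\le r$. Magnifying further only decreases the Hessian term. So by (C), if $x\in\Omega$ and $\rho\ll r$, every limit of $(X/\rho,x)$ has the form $\mathbb R^d\times Z$, and $(u-u(x))/\rho$ converges to the projection. We will choose $x_{j+1}\in\Omega$ and put $u_{j+1}=u-u(x_{j+1})$.

If $d=n$, then $Z$ is always a point. We take any $x_{j+1}\in\Omega$ and set $J=j+1$. Then (b) holds. The derivative at $x_J$ is almost orthogonal, as we see by letting $\rho\to0$ in the means above.

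Now suppose $d<n$. Choose $\eta>0$ with the following property: if the unit ball of a limit space $\mathbb R^d\times Z$ is within Gromov–Hausdorff distance $\eta$ of that of $\mathbb R^d$, then $\mathrm{diam}\,Z\le1/2$. Such an $\eta$ exists by compactness and our third observation. Call $B(x,\rho)$ *flat* if it is at distance less than $\eta\rho$ from the $\rho$-ball in $\mathbb R^d$. For $x\in\Omega$ let
$$\sigma(x)=\sup\{\rho\le r:\ B(x,\rho)\text{ is not flat}\}.$$
We have $\sigma(x)>0$ since $d<n$, and $\sigma(x)\ll r$ uniformly in $x$.

By the Vitali lemma there are disjoint balls $B(x,\sigma(x))$, with $x\in E\cap\Omega$, whose five-fold enlargements cover $E\cap\Omega$. These balls lie in $B(y,2r)$. Summing over them and using volume doubling gives
$$\sum\mathrm{vol}\big(E\cap B(x,5\sigma(x))\big)\ge\mathrm{vol}(E\cap\Omega)\ge c\sum\mathrm{vol}\,B(x,5\sigma(x)).$$
So $(*)$ holds at one of the centres $x_{j+1}$, with $\sigma_{j+1}=\sigma(x_{j+1})$.

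The limit at this scale has the form $\mathbb R^d\times K_{j+1}$. Flatness at radius $2\sigma_{j+1}$ gives $\mathrm{diam}\,K_{j+1}\le1$. The definition of $\sigma$ shows that $K_{j+1}$ is not a point. If $\sigma_{j+1}\ll\rho\ll r$, then $B(x_{j+1},\epsilon\rho)$ is eventually flat for each $\epsilon>0$, so the factor $Z$ at scale $\rho$ is a point. Scales comparable to $r$ or larger are covered by the choice of $r$ and $u$. This gives (a) and (b). The induction ends because the $d_j$ increase.

To obtain (c) we refine these choices. Suppose that $I$ moves $x_j$ by $O(\sigma_j)$, and that its limit action on $Y_j$ preserves the Euclidean coordinate. This is true for $j=0$. If the limit action is non-trivial, we are done.

If it is trivial, choose $r$ so that in addition $I$ moves the points of $B(x_j,10\sigma_j)$ by $\ll r$. For $\gamma\in I$ the harmonic map $u\circ\gamma-u$ is then $\ll r$ on $B(y,99r)$. Its gradient tends to zero on $B(y,50r)$ by the Cheng–Yau estimate. So we may replace $u$ by its average over $I$ before choosing $\Omega$.

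Now $u_{j+1}$ vanishes on the orbit of $x_{j+1}$. Let $\rho\ll r$ be the diameter of this orbit, which is positive as the action is free. By (b) we cannot have $\sigma_{j+1}\ll\rho$. Hence $j+1<J$ and $\rho=O(\sigma_{j+1})$. The limit action on $Y_{j+1}$ preserves the Euclidean coordinate, since $u_{j+1}$ is invariant. This step cannot be repeated indefinitely, so (c) follows. $\square$

For a constant $R\ge3$, let $H_j\subset B$ be the subgroup generated by the elements with $|b|_{x_j}\le R\sigma_j$. Thus $H_0=B$ and $H_J=0$.

**Lemma 3.4.** *If $R$ is large enough, then for each $j\ge1$ the group $H_j$ contains every $b$ with $|b|_{x_j}\le\sigma_{j-1}/R$. Moreover $H_j\subset H_{j-1}$, and all the $H_j$ are $t$-invariant.*

**Proof.** For the first statement, it suffices to show that an element with $R\sigma_j<|b|_{x_j}\le\sigma_{j-1}/R$ is a sum of two strictly shorter elements. If this fails for every $R$, there is a sequence of counterexamples whose lengths $\rho$ satisfy $\sigma_j\ll\rho\ll\sigma_{j-1}$.

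By 3.3(b) and our first observation, $(\tilde X/\rho,\tilde x_j)$ converges to $\mathbb R^{d_j}\times Z$, and the limit group is transitive on $Z$. The limit orbit of the base point is therefore a geodesic space. Approximating a midpoint in this orbit, we find $b'\in B$ such that both $b'$ and $b-b'$ have length $(1/2+o(1))\rho$. This is a contradiction.

It follows that $H_j$ contains all elements of length $O(\sigma_j)$ at $x_j$. These include the generators of $H_{j+1}$, because $d(x_j,x_{j+1})\le6\sigma_j$. They also include the images under $t$ of the generators of $H_j$, because $x_j\in E$ for $j<J$. $\square$

Fix such an $R$. For $j<J$ put $Q_j=H_j/H_{j+1}$, and let $Q_j^t$ be the subspace fixed by $t$. Consider the covering space $\tilde X/H_{j+1}$, based at a lift of $x_{j+1}$ and with distances divided by $\sigma_j$, together with its deck group $B/H_{j+1}$. Denote the equivariant limit by $(\hat Y_j,L_j)$, so that $\hat Y_j/L_j=Y_j$.

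**Lemma 3.5.** *We have $\hat Y_j=\mathbb R^{d_j}\times\mathbb R^{a_j}\times K'_j$, with $K'_j$ compact. The group $L_j\cong\mathbb Z^{a_j}$ acts trivially on the first factor and as a lattice of translations on the second. Moreover:*

*(i) There are surjective homomorphisms $\phi_j:L_j\to Q_j$ such that $\phi_j(\lambda)\to\lambda$ for each $\lambda\in L_j$. Any sequence of deck transformations converging to $\lambda$ is eventually equal to $\phi_j(\lambda)$.*

*(ii) We have $d_{j+1}=d_j+a_j+e_j$ with $e_j\ge0$. The space $K'_j$ is a point if $e_j=0$, and an interval or a circle if $e_j=1$.*

*(iii) We have $a_j\ge\dim Q_j^t$. If $t$ acts non-trivially on $Q_j$, then $a_j\ge\dim Q_j^t+\ell-1$.*

**Proof.** By Lemma 3.4, non-trivial deck transformations move the base point by at least $1/R$. Hence the abelian group $L_j$ is discrete, and $\hat Y_j\to Y_j$ is isometric near the base point. It also follows that two sequences of deck transformations with the same limit eventually agree. Since $B$ has exponent $p\to\infty$, the group $L_j$ is torsion-free.

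Write $\hat Y_j=\mathbb R^{d_j}\times Z$, with $Z/L_j=K_j$. As in [CG], split $Z=\mathbb R^{a_j}\times K'_j$, where $K'_j$ contains no line. Isometries preserve this splitting. The factor $K'_j$ is compact, since otherwise the cocompact action would produce a line from a ray. So $L_j$ acts properly and cocompactly on $\mathbb R^{a_j}$. Being abelian and torsion-free, it is a lattice of translations by Bieberbach's theorem.

Define $\phi_j$ by choosing deck transformations which converge to the members of a basis of $L_j$. These lie in $Q_j$, because they have representatives of length $O(\sigma_j)$. The map is onto because $Q_j$ is generated by such elements. This proves (i).

By 3.3(b), all tangent cones of $\hat Y_j$ at the base point equal $\mathbb R^{d_{j+1}}$. So those of $K'_j$ equal $\mathbb R^{e_j}$, and (ii) follows from (E).

Since $x_j\in E$, the element $t\phi_j(\lambda)$ has a representative of length $O(\sigma_j)$ for each $\lambda\in L_j$. Applying this to a basis and passing to a subsequence, we obtain a fixed endomorphism $\tau$ of $L_j$ with $t\phi_j=\phi_j\tau$. Then $\phi_j(\tau^\ell\lambda-\lambda)=0$ for every term of the sequence, so $\tau^\ell=1$.

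Let $h$ be the rank of the sublattice fixed by $\tau$. As $p\ne\ell$, the fixed subspace of $L_j/pL_j$ has dimension $h$ and maps onto $Q_j^t$. So $h\ge\dim Q_j^t$. If $t$ acts non-trivially on $Q_j$, then $\tau\ne1$. The irreducibility of the $\ell$-th cyclotomic polynomial then gives $a_j\ge h+\ell-1$. $\square$

We can now count dimensions.

**Lemma 3.6.** *For $1\le j<J$ the space $K_j$ is the flat torus $\mathbb R^{a_j}/L_j$. There is an index $k\ge1$ with $A\subset H_k$ and $H_{k+1}\subset A_0$. For $j>k$, the map $\phi_j$ induces an isomorphism $L_j/pL_j\to Q_j$.*

**Proof.** We first show that $a_0=0$. The projection $\hat Y_0\to\mathbb R^{a_0}$ induces a Lipschitz map $Y_0\to\mathbb R^{a_0}/L_0$, which we approximate by continuous maps defined on $X$. Given $\lambda\in L_0$, a shortest loop at $x_1$ representing $\phi_0(\lambda)$ is eventually sent to a loop in the class $\lambda$. Since $\pi_1(X)$ is finite, $\lambda=0$. Therefore $a_0=0$, $Q_0=0$ and $e_0=d_1\ge1$.

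Next let $j$ be the index in 3.3(c). We claim that $e_j\ge2$. As $I$ commutes with $B$ in $G$, each element of $I$ lifts to an isometry of $\tilde X/H_{j+1}$ which commutes with the deck group. We can choose these lifts to move the base point by $O(\sigma_j)$. Their limits preserve the $\mathbb R^{d_j}$ coordinate and commute with $L_j$, so they act on $\mathbb R^{a_j}$ by translations.

If $e_j\le1$, the isometry group of $K'_j$ is solvable, and so these limits generate a solvable group. But this group maps onto the image of $I$ in the isometry group of $Y_j$, which is perfect and non-trivial. This proves the claim.

Since $p\ne\ell$ we have $\sum_j\dim Q_j^t=\dim A_0=n-\ell-1$. Also $t$ acts non-trivially on at least one $Q_k$. Lemma 3.5 now gives
$$n=\sum_j a_j+\sum_j e_j\ge(n-\ell-1)+(\ell-1)+2=n,$$
so all our inequalities are equalities. Since $e_0\ge1$ and some $e_j$ is at least two, we must have $e_0=2$ and $e_j=0$ for $j\ge1$. This gives the first statement.

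Equality also shows that for $j\ne k$ the action of $t$ on $Q_j$ is trivial and $a_j=\dim Q_j$. This gives the last statement. Finally, by semisimplicity $t$ acts trivially on $B/H_k$ and on $H_{k+1}$. So $A\subset H_k$ and $H_{k+1}\subset A_0$. $\square$

The maps from $X$ to the flat spaces $Y_j$ need not be fibrations. We therefore work with the cohomology classes dual to their fibres.

**Proof of Proposition 1.7.** All cohomology has coefficients in $\mathbb F_p$. Let $F$ be a continuous map from an open set $U\subset X$ to an oriented $d$-manifold, and let $w$ be a point with $F^{-1}(w)$ compact. Pulling back the local orientation class at $w$ gives a class
$$[F=w]\in H^d_c(U).$$
This class is unchanged when $F$ and $w$ are deformed, provided the preimage stays in a compact set. It extends by zero to any larger open set.

Put $c_j=[u_j=0]$ for $j\ge1$. By 3.3(b), the zeros of $u_j$ lie within $O(\sigma_j)$ of $x_j$. In particular the only zero of $u_J$ is $x_J$, and it is non-degenerate. The manifold $X$ is orientable since $B$ has odd order. So
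$$c_J\ne0\quad\text{in } H^n(X).\tag{1}$$

For $1\le j<J$ let $U_j=B(x_j,R'\sigma_j)$. Here the constant $R'\ge20$ is large enough for the zeros of $u_j$ to lie in the concentric ball of half the radius. By 3.3(a) and Lemma 3.6 there are continuous approximations
$$F_j=(h_j,f_j):U_j\to\mathbb R^{d_j}\times(\mathbb R^{a_j}/L_j),$$
whose error after rescaling is $\ll r_{j+1}/\sigma_j$. Let $\omega_j$ be the orientation class of the torus. We claim that
$$c_j\cup f_j^*\omega_j=\pm c_{j+1}\quad\text{in }H^*_c(U_j).\tag{2}$$

Indeed $h_j-u_j/\sigma_j$ tends to zero uniformly, so a linear homotopy gives $c_j=[h_j=0]$. The left-hand side of (2) is therefore $[F_j=(0,w)]$, for any point $w$ of the torus. As $d(x_j,x_{j+1})\le6\sigma_j$ and the torus has diameter at most one, we may move $(0,w)$ to $F_j(x_{j+1})$.

This last value is taken only at distances $\ll r_{j+1}$ from $x_{j+1}$. Use Euclidean coordinates centred at it. On $B(x_{j+1},10r_{j+1})$, both $\sigma_jF_j$ and $u_{j+1}$ are approximations to the Euclidean ball with error $\ll r_{j+1}$. So they agree to this accuracy, up to an orthogonal transformation. A second linear homotopy now gives (2).

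Next, let $\theta:B\to\mathbb F_p$ be a homomorphism vanishing on $H_{j+1}$. Regard $\theta\circ\phi_j$ as a class in $H^1(\mathbb R^{a_j}/L_j)$. Then
$$\theta|_{U_j}=f_j^*(\theta\circ\phi_j).\tag{3}$$
To see this, note that $U_j$ is a metric ball, so $\pi_1(U_j,x_{j+1})$ is generated by loops of length $O(\sigma_j)$. Take any sequence of such loops. Their lifts to $\tilde X/H_{j+1}$ subconverge to a path joining the base point of $\hat Y_j$ to its image under some $\lambda\in L_j$. By 3.5(i) the loops eventually represent $\phi_j(\lambda)$ modulo $H_{j+1}$. Their images under $f_j$ eventually represent $\lambda$. This proves (3).

Suppose $k<j<J$. By Lemma 3.6, every class in $H^1(\mathbb R^{a_j}/L_j)$ has the form $\theta\circ\phi_j$. By (3), the class $f_j^*\omega_j$ is then the restriction of some $\xi_j\in H^*(X)$. So (2) gives $c_j\cup\xi_j=\pm c_{j+1}$ in $H^*(X)$. Starting from (1), downward induction shows that
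$$c_{k+1}\ne0\quad\text{in }H^*(X).$$
Applying (2) with $j=k$, we conclude that $f_k^*\omega_k\ne0$ in $H^*(U_k)$.

Finally, $\theta_1,\dots,\theta_m$ vanish on $H_{k+1}\subset A_0$, and they are linearly independent on $H_k\supset A$. As $\phi_k$ is onto, the classes $\theta_i\circ\phi_k$ are linearly independent in the first cohomology of the torus. Their product therefore divides $\omega_k$. By (3), the restriction of $\Theta(M)$ to $U_k$ divides $f_k^*\omega_k$, which is non-zero. Hence $\Theta(M)\ne0$, contrary to the choice of our sequence. $\square$
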